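\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Legendre symbols and a logarithmic saving in Chowla's cosine problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$, we construct a set $A$ of $n$ positive integers such that $\sum_{a\in A}\cos(ax)\geq -C\sqrt n/(\log n)^{c}$ for all real $x$, where $c,C>0$ are absolute constants. Thus the square-root bound conjectured by Chowla in 1965 fails by a power of the logarithm.

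The construction also applies to dense sets: a saving of $\varepsilon$ is achieved at density $\varepsilon^{O(1)}$. As an application, for every large $N$, prime or not, we obtain a circulant graph on $N$ vertices of degree $d\geq \varepsilon^{O(1)}N$ whose smallest eigenvalue is at least $-\varepsilon\sqrt d$.
\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A$ of positive integers, let
$$f_A(x)=\sum_{a\in A}\cos(ax),\qquad\text{and set}\qquad K(n)=\inf_{|A|=n}\Big(-\min_{x\in\R} f_A(x)\Big).$$
Chowla's cosine problem asks for the order of growth of $K(n)$. If $A$ consists of the positive differences of a Sidon set, then $f_A$ is a square minus $O(\sqrt{|A|})$, and so $K(n)=O(\sqrt n)$. Since $f_A$ has mean zero and standard deviation $\sqrt{|A|/2}$, it is natural to expect this to be sharp, and Chowla \cite{Chowla} conjectured that $K(n)=\Omega(\sqrt n)$. The best previous upper bound in the literature is $K(n)\leq(1/2+o(1))\sqrt n$, due to Bu et al.\ \cite{Bu}. Our main result improves its order of magnitude.

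\begin{theorem}[Main theorem]\label{thm:main}
There are absolute constants $c,C>0$ such that for every $n\geq 2$, some set $A$ of $n$ positive integers satisfies
$$\sum_{a\in A}\cos(ax)\geq -\frac{C\sqrt n}{(\log n)^c}\qquad\text{for every }x\in\R.$$
\end{theorem}

In the other direction, the solution of Littlewood's conjecture \cite{Kon,MPS} gives $K(n)=\Omega(\log n)$, which Bourgain \cite{Bourgain} and Ruzsa \cite{Ruzsa} improved to $\exp(\Omega(\sqrt{\log n}))$. Polynomial lower bounds are recent. Balla, Hambardzumyan and Tomon \cite{BHT} used the $\gamma_2$-norm to find large cliques in graphs with bounded smallest eigenvalue or nearly minimal MaxCut. Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} proved polynomial versions of these results and deduced $K(n)\geq n^{1/10-o(1)}$; see also Yip \cite{Yip}. Independently, Bedert \cite{Bedert} gave a Fourier analytic proof, which reaches the exponent $1/5$, and Shankar \cite{Shankar} raised the exponent to $1/4$. If repeated frequencies are allowed, then polylogarithmic upper bounds hold, as shown by Belov and Konyagin \cite{BK}.

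The case in which $A$ has positive density in $\{1,\dots,\max A\}$ has been studied separately \cite{Bu,Sanders}. We deduce Theorem \ref{thm:main} from the following result, which shows that in this case any square-root lower bound must have a constant that decays polynomially with the density.

\begin{theorem}\label{thm:dense}
There is an absolute constant $C>0$ such that the following holds. Let $\varepsilon\in(0,1/2)$ and $n\geq\exp(\varepsilon^{-C})$. Then there is a set of integers $A\subset[1,\varepsilon^{-C}n]$ such that $n/20\leq |A|\leq n$ and $f_A(x)\geq-\varepsilon\sqrt n$ for every $x\in\R$.
\end{theorem}

The constant $c$ in Theorem \ref{thm:main} is small, and our argument does not give a bound of the form $n^{1/2-c}$. Whether such a bound holds remains open.

\subsection{The construction}
It is enough to find a function $F:\Z^3\to[0,1]$ that is almost Boolean and has an almost nonnegative Fourier transform, as Spencer's discrepancy theorem then rounds $F$ to a set.

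Over finite fields, there are well known Boolean examples that beat the square-root bound, such as that of de Caen \cite{deCaen}. We start from the functions
$$(z,v_1,v_2)\mapsto \exp\Big(\frac{2\pi i}{p}\cdot\frac{av_1^2-bv_2^2}{z}\Big)$$
on $\F_p^3$, which are familiar from mutually unbiased bases \cite{WF}. If such a function is suitably defined for $z=0$, then all of its Fourier coefficients have the sign of the Legendre symbol of $ab$. The difficulty is to cut off a periodic function to a finite subset of $\Z^3$. A sharp cutoff destroys positivity, while a smooth one is far from Boolean.

We use a cutoff $Q(x,y)$ with auxiliary variables $y$, into which we substitute the phases above. This cutoff is almost Boolean, and each of its Fourier coefficients in $y$ is, as a function of $x$, either positive or negative definite. Roughly speaking, it is an interval translated by an amount depending on $y$, in such a way that the frequency in $y$ reveals the frequency in $x$. The negative definite coefficients are then corrected by Legendre symbols. To reach accuracy $\delta$, we need to prescribe $\delta^{-O(1)}$ symbols, which is possible once $\log p\geq\delta^{-O(1)}$. This is the source of the logarithm in Theorem \ref{thm:main}.

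\medskip
\textbf{Organization.} Section \ref{sect:app} gives the application to graphs, and Section \ref{sect:prelim} collects the tools we use. In Section \ref{sect:round}, we reduce both theorems to Lemma \ref{lemma:main}. We build the cutoff in Section \ref{sect:coherent}, match its signs with Legendre symbols in Section \ref{sect:signs}, and prove Lemma \ref{lemma:main} in Section \ref{sect:lattice}.

\section{Applications}\label{sect:app}

A \emph{circulant graph} is a Cayley graph of a cyclic group. Disjoint unions of cliques, and the finite field examples mentioned above, rely on the presence of subgroups. The next corollary shows that the smallest eigenvalue can be much less than $\sqrt d$ in absolute value even in groups of prime order.

\begin{corollary}
There is an absolute constant $C'>0$ such that for every $\varepsilon\in(0,1/2)$ and $N\geq\exp(\varepsilon^{-C'})$, there is a circulant graph on $N$ vertices with degree $d\geq\varepsilon^{C'}N$ and smallest eigenvalue at least $-\varepsilon\sqrt d$. If $m$ is its number of edges, then its MaxCut is at most $m/2+\varepsilon m/(2\sqrt d)$.
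\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:dense} with $\varepsilon^4$ in place of $\varepsilon$ and $n=\lfloor\varepsilon^{4C}N/3\rfloor$. The Cayley graph of $\Z/N\Z$ generated by $A\cup-A$ has degree $d=2|A|\geq n/10$. Its eigenvalues are values of $2f_A$, so they are at least $-2\varepsilon^4\sqrt n\geq-\varepsilon\sqrt d$. Finally, a graph with smallest eigenvalue $-\lambda$ has no cut larger than $m/2+\lambda N/4$.
\end{proof}

\section{Preliminaries}\label{sect:prelim}
All implied constants are absolute. We write $\T=\R/\Z$, $e(t)=e^{2\pi it}$, $e_p(t)=e(t/p)$, $\omega=e(1/3)$, $\sinc t=\sin(\pi t)/(\pi t)$, and $f_{\pm}=\max\{\pm f,0\}$.

\subsection{Fourier analysis}
Let $f$ be a continuous, compactly supported function on $\R^d$, and let $\wh f(t)=\int f(x)e(-t\cdot x)\,dx$. We call $f$ \emph{positive definite} if $\wh f\geq0$. In this case the restriction of $f$ to a lattice is a positive definite sequence. That is, for every linear map $x:\Z^d\to\R^d$ of full rank,
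\begin{equation}\label{eq:sample}
\sum_{u\in\Z^d}f(x(u))e(u\cdot\theta)\geq0\qquad\text{for all }\theta\in\T^d.
\end{equation}

Let $\Gamma$ be $\F_3^m$ or $\T^M$, with the uniform probability measure, and let $P:\R^d\times\Gamma\to\R$. We denote by $P_k(x)$ the Fourier coefficients of $P(x,\cdot)$, so that $P(x,\gamma)=\sum_kP_k(x)\omega^{k\cdot\gamma}$ or $P(x,\gamma)=\sum_kP_k(x)e(k\cdot\gamma)$. We write $\wh P(t,k)=\wh{P_k}(t)$. Say that $P$ is \emph{even} if $P(-x,-\gamma)=P(x,\gamma)$. Then $\wh P$ is real and $\wh P(-t,-k)=\wh P(t,k)$.

If $P$ takes values in $[0,1]$, its \emph{mass} and \emph{defect} are
$$\mass(P)=\int\E_\gamma P\,dx\qquad\text{and}\qquad\df(P)=\int\E_\gamma P(1-P)\,dx.$$
Both are $1$-Lipschitz with respect to the $L^1$-norm of $P$. We call $P$ \emph{$R$-tame} if it vanishes for $\|x\|_\infty>R$, is $R$-Lipschitz in $x$ with respect to $\|\cdot\|_\infty$, and has mass at least $1/R$.

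\subsection{Character sums}
Let $p$ be an odd prime and let $\chi$ be the Legendre symbol modulo $p$. For $a\neq0$, completing the square gives
\begin{equation}\label{eq:gauss}
\sum_{\xi\in\F_p}e_p(\xi v-a\xi^2)=\chi(-a)\,\mathfrak g\,e_p\big(v^2/(4a)\big),
\end{equation}
where the Gauss sum $\mathfrak g$ satisfies $\mathfrak g^2=\chi(-1)p$. We also need two estimates of Weil, see \cite[Theorems 5.41 and 5.45]{LN}.

\begin{theorem}[Weil]\label{thm:weil}
\textup{(i)} If $f\in\F_p[t]$ has degree $k\geq1$ and $k$ distinct roots, then $|\sum_{t\in\F_p}\chi(f(t))|\leq(k-1)\sqrt p$.

\textup{(ii)} If $\psi,\psi'$ are nontrivial additive characters of $\F_q$, then $|\sum_{y\neq0}\psi(1/y)\psi'(y)|\leq2\sqrt q$.
\end{theorem}

\subsection{Discrepancy theory}

\begin{theorem}[Spencer \cite{Spencer}]\label{thm:spencer}
For any $a_1,\dots,a_m\in[-1,1]^n$, there exists $\sigma\in\{-1,1\}^n$ such that $|\langle a_j,\sigma\rangle|=O(\sqrt{n\log(2+m/n)})$ for every $j$.
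\end{theorem}

This theorem was applied to nonnegative cosine polynomials by Kolountzakis \cite{Kol}. We use it through the standard dyadic rounding argument of \cite{LSV}.

\begin{lemma}\label{lemma:round}
Let $a_1,\dots,a_m\in[-1,1]^n$, $V\geq1$, and let $x\in[0,1]^n$ satisfy $\sum_ix_i(1-x_i)\leq V$. Then there exists $y\in\{0,1\}^n$ such that $|\langle a_j,x-y\rangle|=O(\sqrt{V\log(2+m/V)})$ for every $j$.
\end{lemma}

\begin{proof}
Whenever $x_i>1/2$, replace $x_i$ by $1-x_i$ and negate the $i$-th coordinate of each $a_j$. Then $\sum_ix_i\leq2V$. Round every $x_i$ down to a multiple of $2^{-k}$, where $2^k\geq n$. This causes an error of at most $1$.

For $l=k,k-1,\dots,1$, consider the coordinates that are odd multiples of $2^{-l}$. There are at most $2^{l+1}V$ of them. Change each by $\pm2^{-l}$, using the signs given by Theorem \ref{thm:spencer}, and reverse all signs if necessary so that $\sum_ix_i$ does not increase. As $t\log(2+m/t)$ is increasing in $t$, this step causes an error of $O(2^{-l/2}\sqrt{V\log(2+m/V)})$. Summing over $l$ finishes the proof.
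\end{proof}

\section{From almost Boolean functions to sets}\label{sect:round}

In this section, we deduce our theorems from the following lemma.

\begin{lemma}\label{lemma:main}
There is an absolute constant $C_1$ such that the following holds for all sufficiently small $\delta>0$ and all $n\geq\exp(\delta^{-C_1})$. There exist positive integers $n_1,n_2,n_3$ with $n_1n_2n_3\leq\delta^{-O(1)}n$, and an even function $F:\Z^3\to[0,1]$ supported in $\prod_i[-n_i,n_i]$, such that
\begin{enumerate}
\item $n/8\leq\sum_uF(u)\leq3n/2$,
\item $\sum_uF(u)(1-F(u))=O(\delta n)$,
\item $\sum_uF(u)e(u\cdot\theta)\geq-n^{0.49}$ for every $\theta\in\T^3$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:dense} assuming Lemma \ref{lemma:main}]
Let $\delta=\varepsilon^{C_2}$ for a large constant $C_2$, and let $F$ be given by Lemma \ref{lemma:main}. Let $\mathcal P$ be the set of nonzero integer points of $\prod_i[-n_i,n_i]$ whose first nonzero coordinate is positive. Since $F$ is even,
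$$\sum_{u\in\mathcal P}F(u)\cos(2\pi u\cdot\theta)\geq-n^{0.49}\qquad\text{for every }\theta\in\T^3.$$
Consider the grid of points $\theta\in\T^3$ for which each $\theta_i$ is a multiple of $1/(20n_i)$. By Bernstein's inequality, a trigonometric polynomial of degree at most $n_i$ in $\theta_i$ has supremum norm at most twice its maximum modulus on this grid. The grid has at most $\delta^{-O(1)}n$ points. Apply Lemma \ref{lemma:round} with $V=\Theta(\delta n)$ to the vectors $(\cos(2\pi u\cdot\theta))_{u\in\mathcal P}$, with $\theta$ ranging over the grid. We get a set $A'\subset\mathcal P$ such that
$$\Big|\sum_{u\in A'}\cos(2\pi u\cdot\theta)-\sum_{u\in\mathcal P}F(u)\cos(2\pi u\cdot\theta)\Big|=O\big(\sqrt{\delta n\log(1/\delta)}\big)$$
for every $\theta\in\T^3$. Hence, the first sum is at least $-\varepsilon\sqrt n$ everywhere, provided $C_2$ and $C$ are large enough. Taking $\theta=0$ shows that $n/20\leq|A'|\leq n$.

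Let $A$ be the image of $A'$ under the map
$$u\mapsto u_1(2n_2+1)(2n_3+1)+u_2(2n_3+1)+u_3.$$
This map is injective and positive on $\mathcal P$, and its values there are at most $\delta^{-O(1)}n$. Every value of $f_A$ is of the form $\sum_{u\in A'}\cos(2\pi u\cdot\theta)$, so $A$ has the desired properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c=1/C$, with $C$ as in Theorem \ref{thm:dense}. For every large $t$, that theorem gives a set of size between $t/20$ and $t$ whose cosine sum is at least $-\sqrt t/(\log t)^c$.

Start with $t_0=n$, choose such a set $A_i$ for $t=t_i$, and put $t_{i+1}=t_i-|A_i|$. Stop when $t_i=O(1)$, and let the last set be arbitrary of size $t_i$. Dilation does not change the minimum of a cosine sum, so we may assume that these sets are disjoint. Their union $A$ has $n$ elements. As $t_{i+1}\leq\frac{19}{20}t_i$, the sets with $t_i\geq\sqrt n$ contribute at least $-O(\sqrt n/(\log n)^c)$ to $f_A$, and the others contribute at least $-O(n^{1/4})$.
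\end{proof}

\section{Coherent functions}\label{sect:coherent}

\begin{definition}
A function $P:\R^d\times\F_3^m\to\R$, continuous and compactly supported in the first variable, is \emph{coherent} if it is even and, for every $k$, either $P_k$ or $-P_k$ is positive definite.
\end{definition}

In this section, we show that a coherent function can be almost Boolean.

\begin{lemma}\label{lemma:coherent}
For every sufficiently small $\delta>0$, there exist $m=O(\log(1/\delta))$, $R=\delta^{-O(1)}$ and a coherent $R$-tame function $P:\R^3\times\F_3^m\to[0,1]$ such that $\df(P)=O(\delta\mass(P))$.
\end{lemma}

It is enough to prove this with $\R$ in place of $\R^3$. Indeed, if $P$ is coherent, then so is $\prod_{i=1}^3P(x_i,\gamma_i)$. This product has mass $\mass(P)^3$ and defect at most $3\df(P)\mass(P)^2$.

\subsection{A translated interval}
Let $\Theta(y)=y_1y_2+y_3y_4$ on $\F_3^4$, let $D_0=\{y:\Theta(y)=0\}$, and let $y^*=(1,1,0,0)$. Writing $\one_{D_0}=\frac13\sum_{\lambda\in\F_3}\omega^{\lambda\Theta}$, we find
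$$\sum_{y\in D_0}\omega^{-k\cdot y}=27\cdot\one_{k=0}+3\big(\omega^{\Theta(k)}+\omega^{-\Theta(k)}\big)\in\{33,6,-3\}.$$
Let $D=D_0\cup\{y^*,-y^*\}$, so $|D|=35$. Define $s:D\to\{-1,0,1\}$ by $s=0$ on $D_0$ and $s(\pm y^*)=\pm1$. Then
$$a(\theta,k):=\sum_{y\in D}e(-\theta s(y))\omega^{-k\cdot y}=\sum_{y\in D_0}\omega^{-k\cdot y}+2\cos\big(2\pi(\theta+k\cdot y^*/3)\big).$$
The crucial point is that $a$ is real and $|a|\geq1$. In particular, its sign does not depend on $\theta$.

We combine copies of $s$ at different scales, in the spirit of Kitaev's phase estimation \cite{Kitaev}. Let $L=\delta^{-16}$ and $r=\lceil140\log L\rceil$, and let $c_1,\dots,c_r\in[0,L]$ be specified later. Put
$$\Gamma=(\F_3^4)^r,\qquad\mathcal D=D^r,\qquad d=|\mathcal D|/|\Gamma|=(35/81)^r=\delta^{O(1)},$$
and define $S(\gamma)=\sum_ic_is(\gamma_i)$ for $\gamma\in\mathcal D$. Let
$$T(t,k)=\E_\gamma\one_{\mathcal D}(\gamma)e(-tS(\gamma))\omega^{-k\cdot\gamma}=\prod_{i=1}^r\frac{a(c_it,k_i)}{81}.$$
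For each $k$, the function $T(\cdot,k)$ has constant sign, and $\log|T(\cdot,k)|$ is $\Lambda$-Lipschitz with $\Lambda=4\pi rL$. Also, $T(t,0)=d\rho(t)$, and by Parseval's identity,
\begin{equation}\label{eq:parseval}
\sum_k|T(t,k)||T(t',k)|=d\rho(t-t'),\qquad\text{where}\qquad\rho(t)=\prod_{i=1}^r\frac{33+2\cos(2\pi c_it)}{35}.
\end{equation}

We use three even functions $W,g,h:\R\to[0,1]$. First, $W(x)=(1-|x|)_+^2$. We have $\wh W(t)=4(\xi-\sin\xi)/\xi^3$ with $\xi=2\pi t$, so $\wh W(t)$ is within constant factors of $(1+t^2)^{-1}$. Second, $g=\one_{[-1/2,1/2]}*W$. Third, $h$ is the convolution of $\one_{[-1/2,1/2]}$ with four copies of the uniform density on $[-\delta/2,\delta/2]$. Then $h$ is $(1/\delta)$-Lipschitz and supported in $[-1,1]$, and it satisfies $\int h=1$ and $\int h(1-h)\leq2\delta$. Moreover,
$$\wh g(t)=\sinc(t)\wh W(t)\qquad\text{and}\qquad\wh h(t)=\sinc(t)\sinc(\delta t)^4,$$
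which gives
\begin{equation}\label{eq:hg}
\wh h_\pm(t)=O\big(\delta^{-4}\,\wh W(t)\,\wh g_\pm(t)\big).
\end{equation}

Our first approximation to $P$ is
$$P^{(0)}(x,\gamma)=\one_{\mathcal D}(\gamma)h(x-S(\gamma)).$$
It is even, it has mass $d$ and defect at most $2\delta d$, and its Fourier transform is $\wh h(t)T(t,k)$. It fails to be coherent only because $\wh h$ changes sign. To measure this failure, define
$$I_\pm(k)=\int\wh g_\pm(t)|T(t,k)|\,dt,$$
and note that $I_\pm(-k)=I_\pm(k)$. The next claim says that for most $k$, one of the two signs dominates.

\begin{claim}\label{claim:scales}
We can choose $c_1,\dots,c_r$ so that $\sum_kI_+(k)I_-(k)=O(dL^{-4})$ and $I_-(0)=O(dL^{-4})$.
\end{claim}

\begin{proof}
Choose the $c_i$ independently and uniformly from $[0,L]$. If $|t|\geq1/L$, then $\E\cos(2\pi c_it)\leq1/2$, so $\E\rho(t)\leq(34/35)^r\leq L^{-4}$. As $\wh g_-$ vanishes on $[-1,1]$, this gives $\E I_-(0)=O(dL^{-4})$. By (\ref{eq:parseval}),
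$$\sum_kI_+(k)I_-(k)=d\iint\wh g_+(t)\wh g_-(t')\rho(t-t')\,dt\,dt'.$$
The pairs with $|t-t'|\geq1/L$ contribute $O(L^{-4})$ to the expectation of the integral. If $|t-t'|<1/L$ and the integrand is nonzero, then a nonzero integer $j$ lies between $t$ and $t'$. In this case $|\wh g(t)|,|\wh g(t')|=O(1/(|j|L))$, so these pairs contribute $\sum_{j\neq0}O(j^{-2}L^{-4})=O(L^{-4})$. The claim follows by Markov's inequality.
\end{proof}

Fix such $c_1,\dots,c_r$.

\begin{claim}\label{claim:pointwise}
We have $I_+(0)=\Omega(d/\Lambda)$. Furthermore, there exists $B=O(\delta^{-4}\Lambda)$, $B\geq1$, such that $\wh h_\pm(t)|T(t,k)|\leq B\,\wh W(t)I_\pm(k)$ for all $t$ and $k$.
\end{claim}

\begin{proof}
Suppose that $\wh g(t)\neq0$. There is an interval of length $1/\Lambda$ with endpoint $t$ on which $\wh g/\wh g(t)=\Omega(1)$. Indeed, if $|t|\leq1/2$, then either choice works, and otherwise we move away from the nearest integer. On this interval, $|T(\cdot,k)|=\Omega(|T(t,k)|)$. Hence $I_\pm(k)=\Omega(\wh g_\pm(t)|T(t,k)|/\Lambda)$. The first assertion is the case $t=0$, $k=0$, and the second follows from (\ref{eq:hg}).
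\end{proof}

\subsection{Removing the sign changes}
Call $k$ \emph{good} if one of $I_+(k)$ and $I_-(k)$ is at least $2B/\delta$ times the other, and call it \emph{bad} otherwise. By the two claims, $k=0$ is good, and $I_+(0)$ is the larger term. We deal with the good frequencies by setting
$$P^{(1)}(x,\gamma)=P^{(0)}(x,\gamma)+\delta\,W(x)\one_{\mathcal D}(\gamma)g(S(\gamma)).$$
Since $g(S)=\int\wh g(t)e(-tS)\,dt$, the transform $\wh{P^{(1)}}(t,k)$ equals the sign of $T(\cdot,k)$ times
$$\wh h(t)|T(t,k)|+\delta\,\wh W(t)\big(I_+(k)-I_-(k)\big).$$
By Claim \ref{claim:pointwise}, this expression lies between $\wh W(t)(\delta I_+(k)-2BI_-(k))$ and $\wh W(t)(2BI_+(k)-\delta I_-(k))$. Therefore, $\wh{P^{(1)}}(\cdot,k)$ does not change sign if $k$ is good, and it is nonnegative if $k=0$. If $k$ is bad, then
\begin{equation}\label{eq:bad}
|\wh{P^{(1)}}(t,k)|\leq b_k\wh W(t),\qquad\text{where}\qquad b_k=2B\max\{I_+(k),I_-(k)\}.
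\end{equation}
In this case $b_k^2\leq8B^3\delta^{-1}I_+(k)I_-(k)$, so Claim \ref{claim:scales} gives
$$\sum_{k\text{ bad}}b_k^2=O(\delta^{-13}r^3d/L)=O(\delta^3r^3d).$$

For bad $k$, we have no preference between the two signs. Following the idea behind the theorem of de Leeuw, Kahane and Katznelson \cite{LKK}, we dominate these coefficients by a random polynomial. Let
$$V(\gamma)=\sum_{k\text{ bad}}\sigma_kb_k\omega^{k\cdot\gamma},$$
with uniformly random signs subject to $\sigma_{-k}=\sigma_k$. Then $V$ is real and even. By Hoeffding's inequality and a union bound over $\Gamma$, for some choice of the signs,
$$\|V\|_\infty=O\Big(\Big(r\sum_{k\text{ bad}}b_k^2\Big)^{1/2}\Big)\leq\delta\sqrt d.$$
Adding a constant to make $V$ nonnegative would cost too much mass. We avoid this with one more variable.

\begin{proof}[Proof of Lemma \ref{lemma:coherent}]
Identify $\Gamma$ with the additive group of $\F_q$, where $q=3^{4r}$. Let $\iota(y)=1/y$ for $y\neq0$, and let $\iota(0)=0$. On $\R\times\Gamma\times\Gamma$, define
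$$P^{(2)}(x,\gamma,y)=P^{(1)}(x,\gamma+\iota(y)).$$
Its Fourier transform at $(t,k,l)$ is $\wh{P^{(1)}}(t,k)\kappa(k,l)$, where $\kappa(k,l)=\E_y\omega^{k\cdot\iota(y)-l\cdot y}$. As $\iota$ is odd, $P^{(2)}$ is even and $\kappa$ is real. We have $\kappa(0,l)=\one_{l=0}$, and $|\kappa(k,l)|\leq3/\sqrt q$ for $k\neq0$ by Theorem \ref{thm:weil}(ii).

Let $\lambda$ be the power of $3$ with $\lambda\sqrt d\leq1<3\lambda\sqrt d$. Then $\lambda^2\leq q$, so $\Gamma$ has a coordinate subspace $H$ of size $q/\lambda^2$, and its dimension is even. Split the coordinates of $H$ into pairs, let $\Theta_H$ be the sum of the products of the pairs, and put $U=\one_H\cdot\operatorname{Re}\omega^{\Theta_H}$. The $l$-th Fourier coefficient of $U$ is $q^{-1}|H|^{1/2}\operatorname{Re}\omega^{\Theta_H(l)}$, which has modulus at least $1/(2\lambda\sqrt q)$. Define the even function
$$P^{(3)}(x,\gamma,y)=6\lambda W(x)\big(V(\gamma)U(y)+\delta\sqrt d\,\one_H(y)\big).$$
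Then $0\leq P^{(3)}\leq12\delta$, and $\|P^{(3)}\|_1=O(\delta\sqrt d/\lambda)=O(\delta d)$.

We check that $P^{(2)}+P^{(3)}$ is coherent by considering each frequency $(k,l)$. If $k=0$, then both transforms are nonnegative. If $k\neq0$ is good, then the transform of $P^{(3)}$ vanishes, and that of $P^{(2)}$ does not change sign. If $k$ is bad, then the transform of $P^{(3)}$ has constant sign and modulus at least $3b_k\wh W(t)/\sqrt q$. By (\ref{eq:bad}), it dominates the transform of $P^{(2)}$.

Hence, $P=(P^{(2)}+P^{(3)})/(1+13\delta)$ is coherent and takes values in $[0,1]$. Its $L^1$-distance from $P^{(0)}(x,\gamma+\iota(y))$ is $O(\delta d)$, so $\mass(P)=(1+O(\delta))d$ and $\df(P)=O(\delta d)$. Finally, $P$ is $O(1/\delta)$-Lipschitz, it vanishes for $|x|>rL+1$, and it has $8r$ variables in $\F_3$.
\end{proof}

\section{Prescribing the signs}\label{sect:signs}

In this section, we move a coherent function to a torus and express its signs by Legendre symbols.

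\begin{lemma}\label{lemma:torus}
There is an absolute constant $C_0$ such that for every sufficiently small $\delta>0$, there exist integers $M=O(\log(1/\delta))$ and $J,R=\delta^{-O(1)}$, and a number $\mu\in[1/R,R]$, with the following property. For every prime $p\geq\exp(\delta^{-C_0})$, there are $\alpha,\beta\in\F_p^M$ and an even $R$-tame function $Q:\R^3\times\T^M\to[0,1]$ such that
\begin{enumerate}
\item[(i)] $\mass(Q)=(1+O(\delta))\mu$ and $\df(Q)=O(\delta\mu)$,
\item[(ii)] $\alpha\cdot j\neq0$ and $\beta\cdot j\neq0$ for every nonzero $j\in\Z^M$ with $\|j\|_\infty\leq2J$,
\item[(iii)] $Q_j=0$ if $\|j\|_\infty>J$,
\item[(iv)] $Q_0$ is positive definite, and so is $\chi\big((\alpha\cdot j)(\beta\cdot j)\big)Q_j$ for every $j\neq0$.
\end{enumerate}
\end{lemma}

The symbol in (iv) does not change when $j$ is scaled, so we first need to make the signs constant along lines. We can afford to prescribe the symbol on only $\delta^{-O(1)}$ lines. On the remaining lines, we change the function instead.

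\begin{proof}
Let $P$, $m$ and $R_0$ be the function and parameters given by Lemma \ref{lemma:coherent}, and set $\mu=\mass(P)$ and $M=2m$. Choose signs $\epsilon(k)=\epsilon(-k)$ such that $\epsilon(k)P_k$ is positive definite. As $P\geq0$ has positive mass, $\epsilon(0)=1$.

\medskip\noindent
\textbf{Step 1. Passing to the torus.}
Define $\zeta:\T\to\F_3$ by $\zeta(y)=\lfloor3y\rfloor-1$ for $y\in[0,1)$. It is odd outside a finite set. For $\kappa\in\F_3\setminus\{0\}$, integrating over the three intervals gives the Fourier series
$$\omega^{\kappa\zeta(y)}=\sum_{j\equiv\kappa\ (\mathrm{mod}\ 3)}\tau(j)e(jy),\qquad\tau(j)=-\frac{3\sqrt3}{2\pi}\cdot\frac{\chi_3(j)}{j},$$
where $\chi_3$ is the Legendre symbol modulo $3$. Note that $|\tau(j)|\leq1/|j|$. For $y=(y',y'')\in\T^m\times\T^m$, let
$$Q^{(1)}(x,y)=P(x,\zeta(y')+\zeta(y'')),$$
with $\zeta$ applied to each coordinate. This function has the same mass and defect as $P$.

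Call $j=(j',j'')\in\Z^M$ \emph{admissible} if $j'\equiv j''\pmod3$ and no nonzero coordinate of $j$ is divisible by $3$. For such $j$, let $k(j)=j'\bmod3$ and $\tau(j)=\prod_{j_i\neq0}\tau(j_i)$. Then $Q^{(1)}_j=\tau(j)P_{k(j)}$ if $j$ is admissible, and $Q^{(1)}_j=0$ otherwise.

By a \emph{line} $\ell$, we mean the set of nonzero multiples of a primitive vector $j_\ell\in\Z^M$. If $\lambda j_\ell$ is admissible, then $3\nmid\lambda$ and $j_\ell$ is admissible. The number $\nu$ of nonzero coordinates of $j_\ell$ is then even, so
\begin{equation}\label{eq:line}
\tau(\lambda j_\ell)=\lambda^{-\nu}\tau(j_\ell)\qquad\text{and}\qquad k(\lambda j_\ell)=\pm k(j_\ell).
\end{equation}
Hence $\epsilon(k(j))\tau(j)$ has the same sign for all admissible $j\in\ell$. Denote this sign by $\sigma^*_\ell$.

Let $Q^{(2)}$ be obtained from $Q^{(1)}$ by convolving in each $y_i$ with the Fej\'er kernel of order $J$. Then $Q^{(2)}$ is even, takes values in $[0,1]$, and has coefficients $\tilde\tau(j)P_{k(j)}$, where $\tilde\tau(j)=\tau(j)\prod_i(1-|j_i|/J)_+$. We put $\tilde\tau(j)=0$ if $j$ is not admissible. Translating $y_i$ by $w\in[-1/2,1/2]$ changes $\zeta(y_i)$ with probability at most $3|w|$, and the mean of $|w|$ under the Fej\'er kernel is $O(J^{-1/2})$. Thus $\|Q^{(2)}-Q^{(1)}\|_1=O(R_0^3MJ^{-1/2})$. Fix $J=\delta^{-O(1)}$, $J\geq M$, such that this distance is at most $\delta\mu$, and put $N=(4J+1)^M$.

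\medskip\noindent
\textbf{Step 2. Major and minor lines.}
Let $\mathcal L$ be the set of lines $\ell$ for which $j_\ell$ is admissible and $\|j_\ell\|_\infty\leq J$. For $j\in\Z^M$, write $\langle j\rangle=\prod_{j_i\neq0}|j_i|$. By (\ref{eq:line}),
$$w_\ell:=\sum_{j\in\ell}|\tilde\tau(j)|\leq4/\langle j_\ell\rangle.$$
Call $\ell\in\mathcal L$ \emph{major} if $\langle j_\ell\rangle\leq X$, and \emph{minor} otherwise. We have
$$\sum_{j\in\Z^M}\langle j\rangle^{-3/2}=\Big(1+2\sum_{i\geq1}i^{-3/2}\Big)^M\leq7^M.$$
Therefore, the number $N_0$ of major lines is at most $7^MX^{3/2}$, and $\sum_{\ell\text{ minor}}w_\ell^2\leq16\cdot7^MX^{-1/2}$. Let $\eta=\delta\mu/(3^mR_0^3)$ and $s=MJ$. We can choose $X=\delta^{-O(1)}$ so that
\begin{equation}\label{eq:minor}
s\sum_{\ell\text{ minor}}w_\ell^2\leq\eta^2.
\end{equation}
Then $N_0=\delta^{-O(1)}$ as well.

\medskip\noindent
\textbf{Step 3. Choosing $\alpha$ and $\beta$.}
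Choose $\alpha,\beta\in\F_p^M$ independently and uniformly. Then (ii) fails with probability at most $2N/p$. For $\ell\in\mathcal L$, let $\sigma_\ell=\chi((\alpha\cdot j_\ell)(\beta\cdot j_\ell))$, replaced by $1$ if it is zero.

\begin{claim}\label{claim:bias}
For every nonempty $\mathcal S\subset\mathcal L$, we have $|\E\prod_{\ell\in\mathcal S}\sigma_\ell|\leq6N^2/p$.
\end{claim}

\begin{proof}
Up to an error of $2N/p$, the expectation is the square of $\E\prod_{\ell\in\mathcal S}\chi(\alpha\cdot j_\ell)$. Write $\alpha=\alpha_0+t\alpha_1$, where $\alpha_0,\alpha_1\in\F_p^M$ and $t\in\F_p$ are independent and uniform. As $p>2J^2$, the vectors $j_\ell$ are pairwise linearly independent modulo $p$. Hence, with probability at least $1-N^2/p$, the polynomial $\prod_{\ell\in\mathcal S}(\alpha_0\cdot j_\ell+t\,\alpha_1\cdot j_\ell)$ in $t$ has degree $|\mathcal S|$ and distinct roots. Theorem \ref{thm:weil}(i) then gives
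$$\Big|\E\prod_{\ell\in\mathcal S}\chi(\alpha\cdot j_\ell)\Big|\leq\frac N{\sqrt p}+\frac{N^2}p\leq\frac{2N}{\sqrt p},$$
and the claim follows.
\end{proof}

Let $\mathcal E$ be the event that $\sigma_\ell=\sigma^*_\ell$ for every major $\ell$. Define the real and even trigonometric polynomial
$$G(y)=\sum_{\ell\text{ minor}}\sigma_\ell\sum_{j\in\ell}|\tilde\tau(j)|e(j\cdot y).$$
Expand $\one_{\mathcal E}=\prod_{\ell\text{ major}}(1+\sigma_\ell^*\sigma_\ell)/2$ and $\one_{\mathcal E}G(y)^{2s}$ as polynomials in the $\sigma_\ell$. The absolute values of their coefficients sum to at most $1$ and $N^{2s}$, respectively. By Claim \ref{claim:bias}, we may compare their expectations with those for independent uniform signs. Using Khintchine's inequality and (\ref{eq:minor}), we get
$$\mathbb P(\mathcal E)\geq2^{-N_0}-\frac{6N^2}p\qquad\text{and}\qquad\E\big[\one_{\mathcal E}G(y)^{2s}\big]\leq2^{-N_0}(2\eta^2)^s+\frac{6N^{2s+2}}p.$$
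Here $N_0+s\log(N/\eta)=\delta^{-O(1)}$. So if $C_0$ is large enough, then $\mathcal E$ and (ii) hold together with probability at least $2^{-N_0-1}$, and the last expectation is at most $2^{1-N_0}(2\eta^2)^s$. Hence, we can fix $\alpha,\beta$ satisfying $\mathcal E$, (ii) and $\int G^{2s}\leq4(2\eta^2)^s$.

The polynomial $G^s$ has at most $(2sJ+1)^M$ frequencies, so $\|G\|_\infty^{2s}\leq(2sJ+1)^M\int G^{2s}$ by the Cauchy--Schwarz inequality. As $s=MJ$ and $M\leq J$, we conclude that $\|G\|_\infty=O(\eta)$.

\medskip\noindent
\textbf{Step 4. Correcting the minor lines.}
Let $\Phi=\sum_k\epsilon(k)P_k$. This function on $\R^3$ is real and even, $|\Phi|\leq3^m$, and $\wh\Phi\geq|\wh{P_k}|$ for every $k$. The function $\Delta(x)=\prod_{i=1}^3(1-|x_i|/(2R_0))_+$ is positive definite, and it is at least $1/8$ on the support of $\Phi$. Put $\eta'=3^m\|G\|_\infty=O(\delta\mu/R_0^3)$, and define
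$$Q(x,y)=\frac{Q^{(2)}(x,y)+\Phi(x)G(y)+8\eta'\Delta(x)}{1+9\eta'}.$$
Then $Q$ is even, takes values in $[0,1]$, and satisfies (iii). We have $\|Q-Q^{(1)}\|_1=O(\delta\mu)$, which gives (i). Moreover, $Q$ is $O(R_0)$-Lipschitz and vanishes for $\|x\|_\infty>2R_0$, so it is $R$-tame for a suitable $R=\delta^{-O(1)}$ with $R\geq\mu$.

It remains to check (iv). The coefficient $Q_0$ is a positive multiple of $P_0+8\eta'\Delta$. If $j\neq0$ and $Q_j\neq0$, then $j$ is admissible and lies on a line $\ell\in\mathcal L$, and the symbol in (iv) equals $\sigma_\ell$. Now
$$(1+9\eta')\sigma_\ell Q_j=\begin{cases}|\tilde\tau(j)|\,\epsilon(k(j))P_{k(j)}&\text{if $\ell$ is major,}\\ |\tilde\tau(j)|\,(\Phi\pm P_{k(j)})&\text{if $\ell$ is minor,}\end{cases}$$
and both functions are positive definite.
\end{proof}

\section{From the torus to the lattice}\label{sect:lattice}

\begin{proof}[Proof of Lemma \ref{lemma:main}]
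Let $M,J,R,\mu$ be given by Lemma \ref{lemma:torus}, and let $N=(4J+1)^M$. By Bertrand's postulate, there is a prime $p$ with $n/7\leq\mu p^{11/4}\leq n$. If $C_1$ is large enough, then $p\geq\exp(\delta^{-C_0})$ and $1/\delta,R,N\leq p^{1/100}$. Let $\alpha,\beta$ and $Q$ be given by Lemma \ref{lemma:torus} for this prime. Set
$$Z=\lfloor p^{1/2}\rfloor,\qquad B=\lfloor p^{1/8}\rfloor,\qquad Y=Zp^2B^2=(1+O(\delta))p^{11/4}.$$
For $u=(z,v_1,v_2)\in\Z^3$, let
$$x(u)=\Big(\frac zZ,\frac{v_1}{pB},\frac{v_2}{pB}\Big)\qquad\text{and, if $p\nmid z$,}\qquad y(u)=\frac1p\cdot z^{-1}(v_1^2\alpha-v_2^2\beta)\in\T^M,$$
where $z^{-1}$ is the inverse of $z$ modulo $p$. Define
$$F(u)=\begin{cases}Q(x(u),y(u))&\text{if }p\nmid z,\\ Q_0(x(u))&\text{if }p\mid z.\end{cases}$$
Then $F$ is even and takes values in $[0,1]$. It is supported in the box with $n_1=RZ<p$ and $n_2=n_3=RpB$. We have $n_1n_2n_3=R^3Y\leq\delta^{-O(1)}n$, as required.

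\medskip\noindent
\textbf{Positivity.}
For $0<\|j\|_\infty\leq J$, put $a_j=\alpha\cdot j$ and $b_j=\beta\cdot j$, which are nonzero. Consider the following positive combination of characters of $\Z^3$:
$$E_j(u)=\frac1p\sum_{\xi_1,\xi_2\in\F_p}e_p\Big(\xi_1v_1+\xi_2v_2-\frac{z\xi_1^2}{4a_j}+\frac{z\xi_2^2}{4b_j}\Big).$$
If $p\nmid z$, then two applications of (\ref{eq:gauss}) give
$$E_j(u)=\chi(a_jb_j)\,e_p\big((a_jv_1^2-b_jv_2^2)/z\big)=\chi(a_jb_j)\,e(j\cdot y(u)).$$
If $p\mid z$, then $E_j(u)=p$ when $p$ divides both $v_1$ and $v_2$, and $E_j(u)=0$ otherwise. Let
$$F^*(u)=Q_0(x(u))+\sum_{0<\|j\|_\infty\leq J}\chi(a_jb_j)Q_j(x(u))E_j(u).$$
By property (iv) and (\ref{eq:sample}), we have $\sum_uF^*(u)e(u\cdot\theta)\geq0$ for every $\theta$.

The functions $F$ and $F^*$ can differ only at points of the box with $z=0$ and $p\mid v_1,v_2$. There are $(2RB+1)^2$ such points, and $|F-F^*|\leq pN$ at each of them. Therefore,
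$$\sum_uF(u)e(u\cdot\theta)\geq-pN(2RB+1)^2\geq-p^{1.3}\geq-n^{0.49},$$
where the last step uses $n\geq p^{2.74}$. This proves (3).

\medskip\noindent
\textbf{Mass and defect.}
Let $\Psi$ be either $Q$ or $Q(1-Q)$. Then $\Psi$ is $R$-Lipschitz in $x$, and it is a trigonometric polynomial in $y$ with frequencies in $[-2J,2J]^M$ and coefficients bounded by $1$. Partition $\Z^3$ into the blocks $\{z\}\times(pw+\{0,\dots,p-1\}^2)$, where $z\in\Z$ and $w\in\Z^2$. The map $x$ sends such a block into the cell
$$[z/Z,(z+1)/Z)\times\big(w/B+[0,1/B)^2\big).$$
These cells tile $\R^3$, and each has volume $p^2/Y$. Only the cells meeting $[-R,R]^3$ matter. Their total volume is $O(R^3)$, and they all have $|z|<p$.

Consider such a cell with $z\neq0$, and let $x_0$ be any of its points. Replacing $x(u)$ by $x_0$ changes $\Psi(x(u),y(u))$ by at most $R/B$. By property (ii) and (\ref{eq:gauss}), the average of $e(j\cdot y(u))$ over the block has modulus $1/p$ whenever $0<\|j\|_\infty\leq2J$. Hence, the average of $\Psi(x(u),y(u))$ over the block is $\Psi_0(x_0)+O(R/B+N/p)$. The relevant cells with $z=0$ have total volume $O(R^2/Z)$. Averaging over $x_0$ and summing over the cells, we obtain
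$$\frac1Y\sum_uF(u)=\mass(Q)+O(\mathcal R)\qquad\text{and}\qquad\frac1Y\sum_uF(u)(1-F(u))=\df(Q)+O(\mathcal R),$$
where
$$\mathcal R=\frac{R^4}B+\frac{R^3N}p+\frac{R^2}Z=O(p^{-1/12})=O(\delta\mu).$$
By property (i) and the choice of $p$, this proves (1) and (2).
\end{proof}

\end{document}
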